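\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\im}{\operatorname{Im}}

\title{Optimal Hardy inequalities with a continuum of poles:\\
Ancona's constant and the failure of model thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two classical extremal problems for the nearest-pole Hardy weight $\operatorname{dist}(x,\Omega^c)^{-2}$. The best Hardy constant valid on all simply connected planar domains lies between Ancona's bound $1/16$ and the value $0.205\ldots$ of the slit plane. We show that it equals neither: it is larger than $1/13$ and at most $9/49$. For convex domains, Benguria, Frank and Loss conjectured that the Hardy--Sobolev--Maz'ya inequality holds with the sharp constant of the half-space. We disprove this in every dimension $n\ge50$. The proofs use an integrated area theorem, the hyperbolic resolvent, a ground-state estimate on domains with iterated slits, and a one-dimensional reflection argument.
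\end{abstract}

\section{Introduction and main results}

An optimal Hardy constant never exceeds the cost of concentrating at one singularity. Whether it equals that cost depends on how the singularities interact. For finitely many poles $a_\alpha$, Jin, Shen and Tang \cite{JST} analyze this alternative for $L^p$ weights built from the averages $\sum_\alpha\mu_\alpha|x-a_\alpha|^{-2}$, where $\mu$ is a probability vector.

We take $p=2$ and pass to the upper envelope of these averages. If the poles range over the complement of a domain $\Omega\subsetneq\R^n$, the envelope is
\[
\sup_{\mu,\ a_\alpha\notin\Omega}\ \sum_\alpha\frac{\mu_\alpha}{|x-a_\alpha|^2}
=\frac1{d_\Omega(x)^2},\qquad d_\Omega(x)=\operatorname{dist}(x,\Omega^c).
\]
Convexity in $\mu$ no longer reduces the problem to one pole. We study two questions about this weight. In each, a model with a single tip or a single face supplies the natural candidate for the optimal constant, and in each we prove that the candidate is wrong.

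\subsection{Simply connected planar domains}

Define
\[
H(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}
\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2/d_\Omega^2},
\qquad
H_*=\inf H(\Omega),
\]
where the second infimum is over simply connected domains $\Omega\subsetneq\R^2$. Ancona \cite{An} deduced $H_*\ge1/16$ from Koebe's one-quarter theorem. Davies \cite{D95} computed the constants of sectors. The smallest belongs to the slit plane, which gives
\begin{equation}\label{eq:old}
\frac1{16}\le H_*\le H\bigl(\mathbb C\setminus[0,\infty)\bigr)=0.205\ldots.
\end{equation}
Better lower bounds hold under additional geometric hypotheses \cite{LS}, and exact values are known for quadrilaterals \cite{BT}. For the whole class, we know of no earlier improvement of either side of \eqref{eq:old}.

\begin{theorem}[The planar constant]\label{thm:planar}
For every simply connected domain $\Omega\subsetneq\R^2$,
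\begin{equation}\label{eq:lower}
\int_\Omega|\nabla u|^2\ge\frac{20}{259}\int_\Omega\frac{u^2}{d_\Omega^2},
\qquad u\in C_c^\infty(\Omega).
\end{equation}
No constant larger than $9/49$ has this property. Thus
\[
\frac1{13}<H_*\le\frac9{49}=0.1836\ldots.
\]
In particular, Ancona's constant is not optimal and the slit plane is not extremal.
\end{theorem}

Both bounds come from a connection with integral means of conformal maps. The lower bound uses the fact that Koebe's estimate cannot be nearly sharp on average. We quantify this by the area method of Shimorin \cite{Sh} and Hedenmalm--Shimorin \cite{HS}. That method concerns holomorphic functions, and our new step transfers it to arbitrary test functions through the hyperbolic resolvent. The upper bound combines a boundary decay argument of Agmon type, as in \cite{D00}, with the conformal snowflakes of Beliaev and Smirnov \cite{BS}.

\subsection{Convex domains and the half-space threshold}

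For $n\ge3$, $q=2n/(n-2)$, and a convex domain $\Omega\subsetneq\R^n$, set
\[
S(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}
\frac{\int_\Omega\bigl(|\nabla u|^2-\frac{u^2}{4d_\Omega^2}\bigr)}{\|u\|_q^2}.
\]
Maz'ya proved that $S(\R^n_+)>0$. Answering a question of Filippas, Maz'ya and Tertikas \cite{FMT}, Frank and Loss \cite{FL} obtained a positive lower bound for $S(\Omega)$ that depends only on $n$.

Concentration at a smooth boundary point gives $S(\Omega)\le S(\R^n_+)$. Benguria, Frank and Loss \cite{BFL} identified $S(\R^3_+)$ with the Sobolev constant and conjectured that the half-space constant is valid on every convex domain. For balls this follows from conformal invariance.

\begin{theorem}[Failure of the half-space threshold]\label{thm:convex}
Let $n\ge50$ and $\Pi=\R^{n-1}\times(-1,1)$. Then
\begin{equation}\label{eq:slab}
\left(\frac{S(\Pi)}{S(\R^n_+)}\right)^n
\le\exp\left(-0.024+\frac{1.07}{n-3}\right)<1.
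\end{equation}
There are also bounded smooth convex domains with $S(\Omega)<S(\R^n_+)$.
\end{theorem}

\paragraph{Scope and organization.}
We do not determine $H_*$, and we do not decide the half-space conjecture for $3\le n<50$. Section~\ref{sec:lower} proves \eqref{eq:lower}, Section~\ref{sec:upper} completes Theorem~\ref{thm:planar}, and Section~\ref{sec:convex} proves Theorem~\ref{thm:convex}.

\section{The lower bound in the plane}\label{sec:lower}

\subsection{Reduction to the second coefficient}

Let $\Hp=\{z=x+iy:y>0\}$ and $dm=y^{-2}\,dx\,dy$, and let $f:\Hp\to\Omega$ be conformal. For $z\in\Hp$, the function
\[
\varphi_z(\xi)=\frac{f\bigl(z+\frac{2iy\xi}{1-\xi}\bigr)-f(z)}{2iyf'(z)}
=\xi+a(z)\xi^2+\cdots
\]
is univalent in the unit disc. Bieberbach's inequality gives $|a|\le2$.

If $\varphi_z$ omits $w$, the same inequality for $w\varphi_z/(w-\varphi_z)$ gives $|a+1/w|\le2$. Choose $w$ corresponding to a boundary point nearest to $f(z)$. Together with the Schwarz lemma, this yields
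\begin{equation}\label{eq:omega}
\frac12\le\omega(z):=\frac{y|f'(z)|}{d_\Omega(f(z))}\le1+\frac{|a(z)|}2\le2.
\end{equation}
By conformal invariance, $H(\Omega)$ is the best constant in
\begin{equation}\label{eq:pullback}
\int_{\Hp}|\nabla u|^2\,dx\,dy\ge H(\Omega)\int_{\Hp}\omega^2u^2\,dm,
\qquad u\in C_c^\infty(\Hp).
\end{equation}
Ancona's bound follows from $\omega\le2$. We shall instead estimate $a$ in the mean.

\subsection{An integrated area inequality}

Prawitz's area theorem (see \cite{HS}) states that if $\varphi(\xi)=\xi+\cdots$ is univalent in the disc, $0<\theta<1$, and $(\xi/\varphi(\xi))^\theta=\sum_{k\ge0}c_k\xi^k$, then
\begin{equation}\label{eq:prawitz}
\sum_{k\ge0}(k-\theta)|c_k|^2\le0.
\end{equation}
The next lemma is a conformally invariant form of the first-order estimate in \cite{HS}. We give a direct proof. Write $\|h\|_\lambda^2=\int_{\Hp}|h|^2y^\lambda\,dm$, and let $(t)_k=t(t+1)\cdots(t+k-1)$.

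\begin{lemma}[Mean square of the second coefficient]\label{lem:area}
Let $\lambda>1$ and $0<\theta<1$. If $g$ is holomorphic in $\Hp$ and $\|g\|_\lambda<\infty$, then
\[
\|ag\|_\lambda^2\le
\left(\frac1\lambda+
\frac{(\lambda+\theta)(\lambda+\theta-1)}{\theta(1-\theta)\lambda(\lambda+1)}\right)\|g\|_\lambda^2.
\]
In particular, $\theta=1/4$ gives $\|ag\|_{4/3}^2\le\frac73\|g\|_{4/3}^2$.
\end{lemma}

\begin{proof}
Let $c_k(z)$ be the coefficients in \eqref{eq:prawitz} for $\varphi_z$, so that $c_0=1$ and $c_1=-\theta a$. Expand
\[
\left(\frac{hf'(z)}{f(z+h)-f(z)}\right)^\theta=\sum_{j\ge0}F_j(z)h^j.
\]
The $F_j$ are holomorphic and $F_0=1$. Substituting $h=2iy\xi/(1-\xi)$ and multiplying by $(1-\xi)^\theta$, we find
\begin{equation}\label{eq:ck}
c_k=\sum_{j=0}^k\frac{(j-\theta)_{k-j}}{(k-j)!}(2iy)^jF_j.
\end{equation}
Each $c_k$ is bounded by \eqref{eq:prawitz}, so each $y^jF_j$ is bounded by induction. Hence $\|F_jg\|_{\lambda+2j}<\infty$. The Paley--Wiener theorem for weighted Bergman spaces lets us write
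\[
F_j(z)g(z)=\int_0^\infty(-i\tau)^j\psi_j(\tau)e^{i\tau z}\,d\tau.
\]
Plancherel's theorem in $x$ and the substitution $t=2\tau y$ give
\begin{equation}\label{eq:plancherel}
\|c_kg\|_\lambda^2
=2\pi\Gamma(\lambda-1)\int_0^\infty\|P_{k,\tau}\|_*^2\,(2\tau)^{1-\lambda}\,d\tau,
\end{equation}
where
\[
P_{k,\tau}(t)=\sum_{j=0}^k\frac{(j-\theta)_{k-j}}{(k-j)!}\psi_j(\tau)t^j,
\qquad
\|P\|_*^2=\int_0^\infty|P|^2\frac{t^{\lambda-2}e^{-t}}{\Gamma(\lambda-1)}\,dt.
\]

We bound $\|P_{k,\tau}\|_*$ from below using only its first two coefficients. For $\beta>0$, let $E_l^\beta(t)={}_1F_1(-l;\beta+1;t)$, the Laguerre polynomial normalized to equal one at zero. For the weight $t^{\beta-1}e^{-t}$ it is orthogonal to $t,\ldots,t^l$. By the Chu--Vandermonde identity,
\[
\int_0^\infty(E_l^\beta)^2t^{\beta-1}e^{-t}\,dt
=\int_0^\infty E_l^\beta\,t^{\beta-1}e^{-t}\,dt
=\frac{\Gamma(\beta)\,l!}{(\beta+1)_l}.
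\]
For $k\ge1$, put $e_0=E_k^{\lambda-1}=1-kt/\lambda+\cdots$ and $e_1=tE_{k-1}^{\lambda+1}$. For $\|\cdot\|_*$, these polynomials are orthogonal to each other and to $t^2,\ldots,t^k$. Their squared norms are
\[
\|e_0\|_*^2=\frac{k!}{(\lambda)_k},\qquad
\|e_1\|_*^2=\lambda(\lambda-1)\frac{(k-1)!}{(\lambda+2)_{k-1}}.
\]
Modulo $t^2$,
\[
P_{k,\tau}\equiv\frac{(-\theta)_k}{k!}\psi_0e_0
+\frac{(1-\theta)_{k-1}}{(k-1)!}\Bigl(\psi_1-\frac\theta\lambda\psi_0\Bigr)e_1.
\]
Therefore
\[
\|P_{k,\tau}\|_*^2\ge A_k|\psi_0|^2
+B_k\,\lambda(\lambda-1)\Bigl|\psi_1-\frac\theta\lambda\psi_0\Bigr|^2,
\]
with equality for $k=1$, where
\[
A_k=\frac{(-\theta)_k^2}{k!\,(\lambda)_k},\qquad
B_k=\frac{(1-\theta)_{k-1}^2}{(k-1)!\,(\lambda+2)_{k-1}}.
\]
Since $A_1=\theta^2/\lambda$ and $B_1=1$, \eqref{eq:plancherel} gives
\begin{equation}\label{eq:ladder}
\|c_kg\|_\lambda^2\ge A_k\|g\|_\lambda^2+B_kY,
\qquad
Y:=\theta^2\Bigl(\|ag\|_\lambda^2-\frac1\lambda\|g\|_\lambda^2\Bigr).
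\end{equation}

Gauss's summation formula, applied to ${}_2F_1(-\theta,1-\theta;\lambda;1)$ and to ${}_2F_1(1-\theta,2-\theta;\lambda+2;1)$, yields
\begin{align*}
\sum_{k\ge0}(k-\theta)A_k
&=-\theta\,\frac{\Gamma(\lambda)\Gamma(\lambda+2\theta-1)}
{\Gamma(\lambda+\theta)\Gamma(\lambda+\theta-1)},\\
\sum_{k\ge1}(k-\theta)B_k
&=(1-\theta)\frac{\Gamma(\lambda+2)\Gamma(\lambda+2\theta-1)}
{\Gamma(\lambda+\theta)\Gamma(\lambda+\theta+1)}.
\end{align*}
Integrate \eqref{eq:prawitz} against $|g|^2y^\lambda\,dm$ and insert \eqref{eq:ladder} for $k\ge1$. We obtain
\[
Y\le\frac\theta{1-\theta}\,
\frac{(\lambda+\theta)(\lambda+\theta-1)}{\lambda(\lambda+1)}\|g\|_\lambda^2,
\]
which is the assertion.
\end{proof}

\subsection{Transfer through the resolvent}

\begin{proposition}[A form bound for the second coefficient]\label{prop:form}
For every $u\in C_c^\infty(\Hp)$,
\[
\int_{\Hp}|\nabla u|^2\,dx\,dy\ge
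\int_{\Hp}\left(\frac5{36}+\frac{|a|^2}{23}\right)u^2\,dm.
\]
\end{proposition}

\begin{proof}
Put $\sigma=5/6$ and $L=-y^2\Delta-\sigma(1-\sigma)$. Then $\sigma(1-\sigma)=5/36$ and $L\ge1/9$ on $L^2(dm)$. The kernel of $L^{-1}$ is \cite[Chapter~1]{Iw}
\[
G(z,z')=\frac{\Gamma(\sigma)^2}{4\pi\Gamma(2\sigma)}\,
\kappa^\sigma\,{}_2F_1(\sigma,\sigma;2\sigma;\kappa),
\qquad \kappa=\frac{4yy'}{|z'-\bar z|^2}.
\]
Let $G_0$ be obtained by replacing the hypergeometric factor by one. Then $0<G_0\le G$. Since $L\sqrt y=\sqrt y/9$ and $G$ is the minimal Green kernel,
\[
\int G(z,z')\sqrt{y'}\,dm(z')\le9\sqrt y.
\]
Two beta integrals give
\[
\int\kappa^\sigma\sqrt{y'}\,dm(z')
=4\pi\frac{\Gamma(\sigma-\frac12)^2}{\Gamma(\sigma)^2}\sqrt y.
\]
Since $\Gamma(1/3)^2/\Gamma(5/3)>7.9$, it follows that
\[
\int G_0(z,z')\sqrt{y'}\,dm(z')
=\frac{\Gamma(1/3)^2}{\Gamma(5/3)}\sqrt y\ge\frac{39}5\sqrt y.
\]

For fixed $z$, the function $G_0(z,z')\sqrt{y'}$ is a constant multiple of $|g(z')|^2(y')^{4/3}$, where $g(z')=(z'-\bar z)^{-5/6}$ is holomorphic. We may therefore apply Lemma~\ref{lem:area} to $G_0$ and use $|a|^2\le4$ for $G-G_0$. This gives
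\begin{equation}\label{eq:schur}
\int G(z,z')|a(z')|^2\sqrt{y'}\,dm(z')
\le\left(36-\Bigl(4-\frac73\Bigr)\frac{39}5\right)\sqrt y=23\sqrt y.
\end{equation}
By Cauchy--Schwarz and the symmetry of $G$,
\[
\iint G\,|ah|(z)\,|ah|(z')\,dm\,dm
\le\iint G\,|h(z)|^2|a(z')|^2\sqrt{y'/y}\,dm\,dm.
\]
Thus \eqref{eq:schur} implies $\bigl\||a|L^{-1}|a|\bigr\|\le23$. Equivalently, $|a|^2\le23L$ as quadratic forms.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:planar}]
By \eqref{eq:omega} and Cauchy--Schwarz,
\[
\omega^2\le\Bigl(1+\frac{|a|}2\Bigr)^2
\le\Bigl(\frac{36}5+\frac{23}4\Bigr)\Bigl(\frac5{36}+\frac{|a|^2}{23}\Bigr).
\]
The first factor on the right is $259/20$. Proposition~\ref{prop:form} and \eqref{eq:pullback} give \eqref{eq:lower}.
\end{proof}

\section{Domains below the slit-plane threshold}\label{sec:upper}

\subsection{A ground-state estimate}

A large Hardy constant forces integrability of negative powers of $|f'|$.

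\begin{lemma}[Negative integral means]\label{lem:agmon}
Let $0<s<2\sqrt{H_*}$. There is $C_s<\infty$ such that every univalent $f$ on $\Hp$ with $f(z+2\pi)=f(z)+2\pi$ satisfies
\[
\int_0^1\!\!\int_0^{2\pi}(y|f'|)^{-s}\,dx\,dy
\le C_s\int_1^2\!\!\int_0^{2\pi}|f'|^{-s}\,dx\,dy.
\]
\end{lemma}

\begin{proof}
The function $\delta=d_{f(\Hp)}\circ f$ is $2\pi$-periodic, and $y|\nabla\delta|\le\omega\delta$ a.e. Choose a smooth $\chi(y)$ equal to one for $y\le1$ and to zero for $y\ge2$, and fix $0\ne\rho\in C_c^\infty(\R)$. For $\varepsilon,R>0$, put
\[
\eta=\chi(y)\rho(x/R)(\delta+\varepsilon)^{-s/2}.
\]
Then $y\eta$ is Lipschitz, has bounded support, and vanishes on $y=0$. By approximation it is admissible in \eqref{eq:pullback}. The ground-state identity
\[
|\nabla(y\eta)|^2=y^2|\nabla\eta|^2+\partial_y(y\eta^2)
\]
gives, with norms in $L^2(dx\,dy)$,
\[
\sqrt{H_*}\,\|\omega\eta\|\le\|y\nabla\eta\|
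\le\frac s2\|\omega\eta\|
+\bigl\|y(\delta+\varepsilon)^{-s/2}\nabla\bigl(\chi(y)\rho(x/R)\bigr)\bigr\|.
\]
Absorb the first term on the right, divide by $\sqrt R$, and let $R\to\infty$. The term containing $\rho'$ disappears, and periodicity reduces the others to one period. Letting $\varepsilon\downarrow0$, we obtain
\[
\Bigl(\sqrt{H_*}-\frac s2\Bigr)^2
\int_0^1\!\!\int_0^{2\pi}\omega^2\delta^{-s}
\le\int_1^2\!\!\int_0^{2\pi}y^2|\chi'|^2\delta^{-s}.
\]
The two-sided bound \eqref{eq:omega} completes the proof.
\end{proof}

\subsection{A periodic slit map}

The map $w\mapsto\cos(w/2)$ is a universal covering of $\mathbb C\setminus[-1,1]$ by $\Hp$. Multiplication by two lifts to a univalent map $\phi:\Hp\to\Hp$ with
\[
\cos\frac{\phi(w)}2=2\cos\frac w2,\qquad
\phi(w)=w+2i\log2+o(1)\quad(\im w\to\infty).
\]
Its image is $\Hp$ with a periodic row of vertical slits removed. Differentiation gives
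\begin{equation}\label{eq:phiprime}
\phi'(w)=(1-\zeta)^{3/2}(1-\zeta^3)^{-1/2},\qquad \zeta=e^{iw}.
\end{equation}
In particular, $\phi(w+2\pi)=\phi(w)+2\pi$.

\begin{lemma}[Height and integral means of the slit map]\label{lem:block}
We have $\im\phi(w)\ge\im w$ on $\Hp$. If $0<y\le1/15$, then
\[
\im\phi(x+iy)\le\frac83,\qquad
\frac1{2\pi}\int_0^{2\pi}|\phi'(x+iy)|^{-6/7}\,dx>1.7.
\]
\end{lemma}

\begin{proof}
The covering sends $\{\im w=y\}$ to the ellipse with foci $\pm1$ and major semiaxis $\cosh(y/2)$. Twice this ellipse lies outside it, and inside the closed confocal ellipse with major semiaxis $2\cosh(y/2)$. Since $2\cosh(1/30)<\cosh(4/3)$, both height bounds follow.

By \eqref{eq:phiprime},
\[
(\phi')^{-3/7}=\exp\Bigl(\frac9{14}\sum_{3\nmid j}\frac{\zeta^j}j\Bigr)
=\sum_{l\ge0}p_l\zeta^l,
\]
where
\[
p_0=1,\qquad
p_l=\frac9{14l}\sum_{\substack{1\le j\le l\\3\nmid j}}p_{l-j}.
\]
The recursion gives
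\[
p_1>0.642,\quad p_2>0.528,\quad p_3>0.25,\quad p_4>0.285,\quad p_5>0.28.
\]
Since $|\zeta|^2\ge e^{-2/15}>7/8$, Parseval's identity bounds the mean from below by $\sum_{l=0}^5p_l^2(7/8)^l>1.703$.
\end{proof}

\subsection{Iteration across scales}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:planar}]
Let $s=6/7$. Starting from $f_0(z)=z$, define
\[
f_{N+1}(z)=\phi\bigl(\vartheta_N+f_N(40z)/40\bigr),
\]
with real phases $\vartheta_N$ to be chosen. Each $f_N$ is a univalent self-map of $\Hp$ that commutes with translation by $2\pi$. Moreover,
\begin{equation}\label{eq:chain}
f_{N+1}'(z)=\phi'\bigl(\vartheta_N+f_N(40z)/40\bigr)f_N'(40z).
\end{equation}

Put $y_N=\frac83\,40^{-N}$. By Lemma~\ref{lem:block} and induction, $\im f_N(z)\ge y$ everywhere, and $\im f_N(z)\le8/3$ for $y\le y_N$. Let $I_N$ be the mean of $|f_N'|^{-s}$ over $(0,2\pi)\times(0,y_N)$.

For $y\le y_{N+1}$, the argument of $\phi'$ in \eqref{eq:chain} has height at most $1/15$. Hence the average of $I_{N+1}$ over $\vartheta_N\in(0,2\pi)$ is at least $1.7\,I_N$. We may choose the phases successively so that $I_N\ge1.7^N$. For $N\ge1$ this gives
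\[
\int_0^1\!\!\int_0^{2\pi}(y|f_N'|)^{-s}\,dx\,dy
\ge2\pi\,y_N^{1/7}\,1.7^N.
\]
The right-hand side tends to infinity, because $1.7^7>41>40$.

On the other hand, \eqref{eq:phiprime} gives $\bigl|\log|\phi'(w)|\bigr|\le Ce^{-\im w}$ for $\im w\ge1$. By \eqref{eq:chain},
\[
\bigl|\log|f_N'(z)|\bigr|\le C\sum_{j\ge0}e^{-40^j}\qquad(y\ge1),
\]
uniformly in $N$. The conclusion of Lemma~\ref{lem:agmon} therefore fails for $s=6/7$. Thus $2\sqrt{H_*}\le6/7$, that is, $H_*\le9/49$.
\end{proof}

\section{Convex domains below the half-space threshold}\label{sec:convex}

Throughout this section, $n\ge4$. The guiding idea is that Sobolev inequalities on products of large dimension approach logarithmic Sobolev inequalities, as in \cite{BP}. We work at finite $n$ to keep the estimates explicit.

\subsection{One-dimensional reductions}

For an open interval $I$, define
\[
E_I[\psi]=\int_I\Bigl(|\psi'|^2-\frac{\psi^2}{4d_I^2}\Bigr),
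\qquad
N(I)=\inf_{0\ne\psi\in H_0^1(I)}
\frac{E_I[\psi]\,\|\psi\|_2^{2n-2}}{\|\psi\|_q^{2n}}.
\]
For $I=\R$ the Hardy term is omitted. The quotient is dilation invariant, so all bounded intervals have the same constant, denoted by $N_b$. Put $N_+=N((0,\infty))$ and
\[
K_n=\frac{n^n}{(n-1)^{n-1}}\Bigl(\frac{n-2}2\Bigr)^{2n-2}|\mathbb S^{n-1}|^2.
\]

\begin{lemma}[Comparison with interval constants]\label{lem:reduction}
We have
\[
S(\R^n_+)^n\ge K_nN_+,\qquad
S(\Pi)^n\le\frac{n-2}{n-3}K_nN_b,\qquad
N(\R)\ge\frac{\pi e}2\Bigl(1-\frac2n\Bigr).
\]
\end{lemma}

\begin{proof}
We use the elementary identity
\begin{equation}\label{eq:scaling}
\inf_{\ell>0}\bigl(A\ell^{-(n-1)}+B\ell\bigr)^n
=\frac{n^n}{(n-1)^{n-1}}AB^{n-1},\qquad A,B\ge0.
\end{equation}

The substitution $u=x_n^{-(n-2)/2}v$ turns the half-space quotient into
\[
\|v\|_q^{-2}\int\Bigl(|\nabla v|^2-\frac{(n-1)^2}4v^2\Bigr)
\]
on hyperbolic $n$-space. Symmetric decreasing rearrangement there preserves Lebesgue norms and does not increase the Dirichlet integral \cite{Ba}. It therefore suffices to consider radial functions in the ball model, where the energy is
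\[
\int_{|x|<1}\Bigl(|\nabla u|^2-\frac{u^2}{(1-|x|^2)^2}\Bigr).
\]
Writing $u=|x|^{-(n-2)/2}\psi(t)$ with $t=-\log|x|$, the quotient becomes
\[
\frac{|\mathbb S^{n-1}|^{2/n}}{\|\psi\|_q^2}
\int_0^\infty\Bigl(|\psi'|^2-\frac{\psi^2}{4\sinh^2t}+\frac{(n-2)^2}4\psi^2\Bigr)dt.
\]
Now $\sinh t\ge t$ and \eqref{eq:scaling} prove the first inequality.

For the second, test on $\Pi$ with $U(\ell x')\psi(x_n)$, where
\[
U(x')=(1+|x'|^2)^{-(n-2)/2}\in H^1(\R^{n-1}).
\]
With $J=2^{-n}|\mathbb S^{n-1}|$, beta integrals give
\[
\|U\|_q^q=J,\qquad \|\nabla U\|_2^2=(n-2)^2J,\qquad
\|U\|_2^2=\frac{4(n-2)}{n-3}J.
\]
Optimizing in $\ell$ by \eqref{eq:scaling}, and then in $\psi$, we obtain
\[
S(\Pi)^n\le\frac{n^n}{(n-1)^{n-1}}\,
\frac{\|U\|_2^2\|\nabla U\|_2^{2n-2}}{\|U\|_q^{2n}}\,N_b
=\frac{n-2}{n-3}K_nN_b.
\]

Finally, the sharp Sobolev constant of $\R^n$ is $S_n=\frac{n(n-2)}4|\mathbb S^n|^{2/n}$. Testing with $|x|^{-(n-2)/2}\psi(\ell\log|x|)$ and optimizing gives $S_n^n\le K_nN(\R)$. Thus
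\[
N(\R)\ge\frac{\pi(n-2)}4\Bigl(\frac{n-1}{n-2}\Bigr)^{n-1}
\frac{\Gamma(n/2)^2}{\Gamma((n+1)/2)^2}.
\]
The power is at least $e$, and the last ratio is at least $2/n$ by log-convexity of $\Gamma$.
\end{proof}

\begin{lemma}[Two estimates on bounded intervals]\label{lem:interval}
We have $N_b<2.788$. If $I=(-r,r)$ and $\psi\in H_0^1(I)$, then
\begin{equation}\label{eq:lamb}
E_I[\psi]\ge\frac7{8r^2}\|\psi\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
On $I=(-1,1)$, let $\psi_0^2=\frac34(1-t^2)$. Then $\|\psi_0\|_2=1$ and $-\psi_0''=(1-t^2)^{-2}\psi_0$. Logarithmic cut-offs at the endpoints give $0\le\eta_j\le1$ with $\eta_j\to1$ and $\int\psi_0^2|\eta_j'|^2\to0$. By the ground-state representation,
\[
E_I[\psi_0\eta_j]\longrightarrow
\int_I\Bigl(\frac1{(1-t^2)^2}-\frac1{4d_I^2}\Bigr)\psi_0^2
=\frac38(1+2\log2).
\]
Jensen's inequality gives
\[
\|\psi_0\|_q^{2n}\ge\exp\Bigl(2\int_I\psi_0^2\log\psi_0^2\Bigr)=9e^{-10/3}.
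\]
Hence $N_b\le(1+2\log2)e^{10/3}/24<2.788$.

Inequality \eqref{eq:lamb} is a slightly weakened form of the sharp estimate in \cite{AW}. To prove it, take $r=1$ and $h(t)=\sqrt t\,J_0(\sqrt{7/8}\,t)$, where $J_0$ is the Bessel function. On $(0,1]$ this function is positive and solves $-h''=(\frac1{4t^2}+\frac78)h$. Moreover,
\[
2h'(1)=\sum_{k\ge0}(-1)^k\frac{1+4k}{(k!)^2}\Bigl(\frac7{32}\Bigr)^k>0.01,
\]
as the first four terms show. Thus $h\circ d_I$ is a positive weak supersolution on $I$, and \eqref{eq:lamb} follows.
\end{proof}

\subsection{Reflection at the median}

A function on the half-line splits into a part near the singular endpoint and a part that sees little of the Hardy potential. Reflection compares these parts with $N_b$ and $N(\R)$, respectively.

\begin{proposition}[Comparison of the interval and the half-line]\label{prop:split}
Let $\beta=5/7$, and suppose that $N(\R)\ge\gamma N_b$ for some $\gamma>0$. Then
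\[
N_b\le\frac1{\sqrt{\beta\gamma}}
\exp\left(\frac{\log^2(\gamma/\beta)}{8(n-3)}\right)N_+.
\]
\end{proposition}

\begin{proof}
Let $\psi\in H_0^1(0,\infty)$ satisfy $\|\psi\|_2=1$, and choose $r$ with $\int_0^r\psi^2=1/2$. Define
\[
\psi_1(t)=\psi(r-|t|)\quad(|t|<r),\qquad
\psi_2(t)=\psi(r+|t|)\quad(t\in\R).
\]
Both have $L^2$ norm one. Put $A=E_{(-r,r)}[\psi_1]$, $B=E_{\R}[\psi_2]$, and $E=E_{(0,\infty)}[\psi]$. By \eqref{eq:lamb},
\[
2E\ge A+B-\frac1{4r^2}\ge\beta A+B.
\]
Let $\varepsilon=1/(n-2)$ and $\nu=1/(n-3)=\varepsilon/(1-\varepsilon)$. The definitions of $N_b$ and $N(\R)$, followed by H\"older's inequality, give
\[
N_b^\varepsilon\int_0^\infty|\psi|^q
\le\frac{A^\varepsilon+(B/\gamma)^\varepsilon}2
\le E^\varepsilon\left(\frac{\beta^{-\nu}+\gamma^{-\nu}}2\right)^{1-\varepsilon}.
\]
Raise this to the power $n-2$ and take the infimum over $\psi$. We obtain
\[
N_b\le(\beta\gamma)^{-1/2}
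\cosh^{\,n-3}\Bigl(\frac\nu2\log\frac\gamma\beta\Bigr)N_+.
\]
It remains to use $\cosh t\le e^{t^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
For $n\ge50$, Lemmas~\ref{lem:reduction} and~\ref{lem:interval} give
\[
N(\R)>4.099>1.47\cdot2.788>1.47\,N_b.
\]
Take $\gamma=1.47$ in Proposition~\ref{prop:split}, so that $\beta\gamma=1.05$ and $\gamma/\beta=2.058$. Lemma~\ref{lem:reduction} and $\frac{n-2}{n-3}\le e^{1/(n-3)}$ yield
\[
\left(\frac{S(\Pi)}{S(\R^n_+)}\right)^n
\le\exp\left(-\frac{\log1.05}2+\frac{1+\frac18\log^2 2.058}{n-3}\right).
\]
Since $\frac12\log1.05>0.024$ and $\frac18\log^2 2.058<0.07$, this proves \eqref{eq:slab}.

Choose $u\in C_c^\infty(\Pi)$ whose quotient is below $S(\R^n_+)$, and a bounded smooth convex domain $\Omega$ with $\operatorname{supp}u\subset\Omega\subset\Pi$. Then $d_\Omega\le d_\Pi$, so the same function gives $S(\Omega)<S(\R^n_+)$.
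\end{proof}

\paragraph{Consequences and remaining questions.}
The last argument also applies in the plane. For every $c>9/49$, there are polygons and smooth Jordan domains with $H(\Omega)<c$. The value of $H_*$ in $[20/259,\,9/49]$ remains unknown. Lemmas~\ref{lem:area} and~\ref{lem:agmon} bound it from both sides by integral means of univalent functions. For convex domains, it remains to find the first dimension in which the half-space constant fails, and to identify the optimal domain when it does.

\end{document}
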